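\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Lip}{\mathrm{Lip}}

\begin{document}

\title[Exponential mixing and shrinking targets]{Exponential mixing implies the shrinking target property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be a $C^{1+\alpha}$ map of a closed manifold which preserves a volume $\mu$ and has exponential decay of correlations. Let $(B_i)$ be a sequence of balls with $\sum_i\mu(B_i)=\infty$. We ask whether $T^ix\in B_i$ infinitely often for $\mu$ a.e.\ $x$, assuming nothing about hyperbolicity or return times.

We show that concentric or nested balls are always strongly Borel--Cantelli, for every centre and every choice of radii, with an error term of essentially square root size. The same is true of balls with arbitrary centres if $T$ is not invertible or has a dominated splitting. For general $T$, balls with arbitrary centres are strongly Borel--Cantelli as soon as $\mu(B_i)\ge c/i$. Some restriction on moving centres is necessary. Using a Besicovitch set, we construct an exponentially mixing area preserving $C^{1+\alpha}$ surface diffeomorphism and a sequence of balls of infinite total area which almost every orbit enters only finitely often.
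\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a map of a metric space which preserves a probability measure $\mu$. Given measurable sets $(B_i)_{i\ge1}$, put
\[
S_n(x)=\sum_{i=1}^n1_{B_i}(T^ix),\qquad E_n=\sum_{i=1}^n\mu(B_i).
\]
By the Borel--Cantelli lemma, $S_n$ is bounded almost everywhere if $E_n$ is bounded. A sequence with $E_n\to\infty$ is called \emph{Borel--Cantelli} (BC) if $S_n\to\infty$ almost everywhere, and \emph{strongly Borel--Cantelli} (SBC) if $S_n/E_n\to1$ almost everywhere. Following Fayad~\cite{Fayad}, the system has the \emph{shrinking target property} if every sequence of concentric balls with $E_n\to\infty$ is BC.

Philipp~\cite{Philipp} proved the SBC property for intervals under several expanding maps. Chernov and Kleinbock~\cite{CK} treated cylinders and rectangles in uniformly hyperbolic systems, and Dolgopyat~\cite{D} treated balls in a class of rapidly mixing partially hyperbolic systems. For non-uniformly expanding maps there are results of Kim~\cite{Kim}, Gou\"ezel~\cite{Gouezel} and Gupta, Nicol and Ott~\cite{GNO}. All of these use specific hyperbolic structure.

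Mixing alone is not enough. Fayad~\cite{Fayad} found analytic volume preserving maps which are mixing of all orders and lack the shrinking target property. Galatolo, Rousseau and Saussol~\cite{GRS} found examples with polynomial decay of correlations.

Haydn, Nicol, Persson and Vaienti~\cite{HNPV} began the study of what exponential decay of correlations gives by itself. They obtained the SBC property for balls with $\mu(B_i)\ge(\log i)/i$. For smaller balls they added hypotheses on return times, known for almost every centre in particular systems. In the preprint version they ask whether a smooth volume preserving system with exponential decay can have a sequence of balls with $\mu(B_i)\ge1/i$ which is not BC. The journal version obtains the BC property, without asymptotics, when $\mu(B_i)$ is comparable to $1/i$. Luzia~\cite{Luzia} obtained the SBC property when $E_n\ge\log n\,\log\log n\,(\log\log\log n)^{\gamma}$ with $\gamma>1$. Dolgopyat, Fayad and Liu~\cite{DFL} proved multiple Borel--Cantelli lemmas under multiple mixing and conditions on short returns.

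The common difficulty is that decay of correlations gives no direct information on the returns of a ball of radius $r$ before a time of order $\log(1/r)$. In this paper we show that for smooth maps these returns can nevertheless be controlled. For a $C^{1+\alpha}$ volume preserving map with exponential decay of correlations we prove the following.
\begin{itemize}
\item[(a)] Every sequence of concentric or nested balls with $E_n\to\infty$ is SBC. More precisely, for each $\epsilon>0$ and $\mu$ a.e.\ $x$,
\begin{equation}\label{eq:main}
S_n(x)=E_n+O\big(E_n^{1/2}\log^{3/2+\epsilon}E_n\big).
\end{equation}
The centre is arbitrary and the radii need not be monotone (Theorem~\ref{thm:fixed}).
\item[(b)] Balls with arbitrary centres are SBC if $E_n\ge c(\log n)^{\gamma}$, for a certain $\gamma<1$ depending on the system. This includes the case $\mu(B_i)\ge1/i$. If $T$ is not invertible or has a dominated splitting, then \eqref{eq:main} holds for all sequences of balls with $E_n\to\infty$ (Theorem~\ref{thm:moving}).
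\item[(c)] For moving centres, $E_n\to\infty$ does not in general imply even the BC property (Theorem~\ref{thm:example}).
\end{itemize}

There are two ideas behind (a). A Cauchy--Schwarz argument reduces the problem to returns so short that the map is almost linear on the ball. Then exponential mixing itself forces the derivative to be large along every orbit segment which almost closes up. The second step is a uniform version of the argument by which Dolgopyat, Kanigowski and Rodriguez Hertz~\cite{DKRH} deduce a positive Lyapunov exponent from exponential mixing.

The example in (c) starts from the volume preserving blow-up of Katok and Lewis~\cite{KL}. We perturb it so that the preimages of certain balls are long parallelograms, and we arrange these in a Besicovitch configuration.

Almost sure asymptotics will come from the following result~\cite[Chapter~1, Lemma~10]{Sprindzuk}.

\begin{prop}[Sprind\v zuk]\label{prop:spr}
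Let $f_i\ge0$ be random variables and let $0\le g_i\le h_i\le1$ be numbers with $\theta(n)=\sum_{i\le n}h_i\to\infty$. Suppose that for all $m<n$
\[
\int\Big(\sum_{m<i\le n}(f_i-g_i)\Big)^2d\mu\le C\sum_{m<i\le n}h_i .
\]
Then for each $\epsilon>0$, almost surely, $\sum_{i\le n}(f_i-g_i)=O(\theta(n)^{1/2}\log^{3/2+\epsilon}\theta(n))$.
\end{prop}

\section{Assumptions}

Let $M$ be a closed connected Riemannian manifold of dimension $d$. Let $T\colon M\to M$ be a $C^{1+\alpha}$ map, $0<\alpha\le1$, not necessarily invertible, and let $\mu$ be an invariant Borel probability measure with support $X$. Balls are open, have positive radius and are centred in $X$. We write $B_i=B(p_i,r_i)$. The letters $C,c$ denote positive constants which may change from line to line.

We assume that there are $a,\beta>0$, and $r_0\in(0,1)$ less than the injectivity radius, such that:
\begin{itemize}
\item[(A)] For Lipschitz functions $\phi,\psi$ and $k\ge0$,
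\[
\Big|\int\phi\cdot\psi\circ T^k\,d\mu-\int\phi\,d\mu\int\psi\,d\mu\Big|\le Ce^{-ak}\|\phi\|_{\Lip}\|\psi\|_{\Lip}.
\]
\item[(B)] For $p\in X$, $r\ge0$ and $\epsilon>0$, we have $\mu\{x:r\le d(x,p)<r+\epsilon\}\le C\epsilon^\beta$.
\item[(R)] For $p\in X$ and $r>0$, we have $\mu(B(p,2r))\le C\mu(B(p,r))$. Moreover, for $r\le r_0$, unit vectors $e\in T_pM$, $t\in\R$ and $\epsilon>0$,
\[
\mu\{\exp_pv:|v|<r,\ |\langle v,e\rangle-t|\le\epsilon r\}\le C\epsilon^\beta\mu(B(p,r)).
\]
\end{itemize}

\begin{remark}
We call $\mu$ a \emph{volume} if it has a continuous positive density. A volume satisfies (B) and (R) with $\beta=1$, so in that case (A) is the only hypothesis. Conditions (A) and (B) are essentially those of~\cite{HNPV}. Condition (R) says that $\mu$ is doubling and absolutely decaying in the sense of~\cite{KLW}. It does not involve the dynamics.
\end{remark}

Iterating the doubling condition gives $D>0$ such that
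\begin{equation}\label{eq:lower}
\mu(B(p,r))\ge cr^D\qquad(p\in X,\ r\le1).
\end{equation}

\section{Very short returns and the variance of $S_n$}

Put $\mu_i=\mu(B_i)$, $\ell_i=1+\log(1/\mu_i)$, $\hat B_i=T^{-i}B_i$ and
\[
c_{ij}=|\mu(\hat B_i\cap\hat B_j)-\mu_i\mu_j|.
\]

\begin{lemma}\label{lem:balls}
There is $\eta>0$ such that for all balls $B,B'$ and all $k\ge0$,
\[
|\mu(B\cap T^{-k}B')-\mu(B)\mu(B')|\le Ce^{-\eta k}.
\]
\end{lemma}

\begin{proof}
Approximate each indicator function by a radial function which falls linearly from $1$ to $0$ across an annulus of width $\epsilon\le1$. By (A) and (B) the left side is at most $C\epsilon^\beta+C\epsilon^{-2}e^{-ak}$. Take $\epsilon=e^{-ak/(2+\beta)}$.
\end{proof}

Given $K>0$, we call a pair of indices $i\ne j$ \emph{$K$-close} if
\[
\max(r_i,r_j)\le e^{-K|i-j|}.
\]
The next proposition holds for every $K$, however large. It does not use the smoothness of $T$.

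\begin{prop}\label{prop:reduction}
For each $K>0$ there is $C$ such that, for every sequence of balls and every finite set $I$ of indices,
\[
\sum_{i,j\in I}c_{ij}\le C\sum_{i\in I}\mu_i+C\sum_{\substack{i,j\in I\\ K\text{-close}}}\mu(\hat B_i\cap\hat B_j).
\]
\end{prop}

\begin{proof}
By symmetry it is enough to sum over pairs with $\ell_i\le\ell_j$. Write $k=|i-j|$. We always have $c_{ij}\le\mu_j$, so Lemma~\ref{lem:balls} gives $c_{ij}\le Ce^{-\max(\ell_j,\eta k)}$. If $\max(\ell_j,\eta k)\ge2\ell_i$, then $c_{ij}\le C\mu_ie^{-\eta k/2}$. These pairs contribute at most $C\sum_i\mu_i$.

The remaining pairs satisfy
\begin{equation}\label{eq:remaining}
\ell_i\le\ell_j<2\ell_i,\qquad|i-j|<2\ell_i/\eta .
\end{equation}
For fixed $i$, the sum of $\mu_i\mu_j$ over such $j$ is at most $C\ell_i\mu_i^2\le C\mu_i$. It remains to bound the sum of $\mu(\hat B_i\cap\hat B_j)$ over the pairs \eqref{eq:remaining}.

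By \eqref{eq:lower}, $\ell_i\le C+D\log^+(1/r_i)$. Hence we can fix $\delta>0$ so small that $1\le k\le\delta\ell_i$ implies $r_i\le e^{-Kk}$. Partition $I$ into the cells
\[
Q_{l,b}=\{i\in I:2^l\le\ell_i<2^{l+1},\ b\delta2^l\le i<(b+1)\delta2^l\},
\]
where $l,b\ge0$ are integers. Two distinct indices in one cell are $K$-close.

Write $Q\sim Q'$ if some pair satisfying \eqref{eq:remaining} has one index in $Q$ and the other in $Q'$. The levels $l$ of such cells differ by at most one, and their distance in time is at most $2^{l+2}/\eta$. So each cell is related to a number of cells which is bounded in terms of $\delta$ and $\eta$. Put $N_Q=\sum_{i\in Q}1_{\hat B_i}$. The sum to be bounded is at most
\[
\sum_{Q\sim Q'}\int N_QN_{Q'}\,d\mu\le\frac12\sum_{Q\sim Q'}\int(N_Q^2+N_{Q'}^2)\,d\mu\le C\sum_Q\sum_{i,j\in Q}\mu(\hat B_i\cap\hat B_j).
\]
The last sum contains only diagonal terms and $K$-close pairs.
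\end{proof}

\section{Sequences $(B_i)$ of concentric or nested balls}

\begin{thm}\label{thm:fixed}
Suppose that (A), (B) and (R) hold. Let $(B_i)$ be a sequence of balls, any two of which intersect, with $\sum_i\mu(B_i)=\infty$. Then \eqref{eq:main} holds for $\mu$ a.e.\ $x$.

In particular, every $C^{1+\alpha}$ volume preserving map with exponential decay of correlations has the shrinking target property.
\end{thm}

\begin{remark}
The centre may be periodic, or arbitrarily well approximated by periodic points. Applied to a constant sequence, the proof also gives
\[
\sum_{k\ge1}|\mu(B\cap T^{-k}B)-\mu(B)^2|\le C\mu(B),
\]
with one constant $C$ for all balls $B$.
\end{remark}

We begin with a Taylor estimate. Embed $M$ isometrically in a Euclidean space and extend $T$ to a compactly supported $C^{1+\alpha}$ map of that space. By the chain rule, the derivative of the $k$th iterate has $C^\alpha$ norm at most $C^k$. Also $|\exp_pv-p-v|\le C|v|^2$. So there is $\Lambda>0$ such that, for $k\ge1$, the map $T^k$ is $e^{\Lambda k}$-Lipschitz and
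\begin{equation}\label{eq:taylor}
|T^k(\exp_pv)-T^kp-DT^k(p)v|\le e^{\Lambda k}|v|^{1+\alpha}\qquad(|v|\le r_0).
\end{equation}
Put $K_0=2\Lambda/\alpha$. Enlarging $\Lambda$, we may assume that $e^{-K_0/2}\le r_0$.

\begin{lemma}\label{lem:expansion}
There are integers $m,k_0\ge1$ and $\chi>0$ with the following property. If $k\ge k_0$ and $x_0,\dots,x_m\in X$ satisfy $d(T^kx_j,x_{j+1})\le e^{-K_0k}$ for all $j<m$, then $\|DT^k(x_j)\|\ge e^{\chi k}$ for some $j<m$.
\end{lemma}

\begin{proof}
Choose $m>DK_0/\eta$ and put $\chi=K_0/(4m)$ and $\rho=e^{-K_0k/2}$. Suppose that $\|DT^k(x_j)\|<e^{\chi k}$ for all $j<m$. Since $e^{\Lambda k}\rho^\alpha=1$, estimate \eqref{eq:taylor} gives a constant $C_1\ge1$ such that
\[
d(T^ky,T^kx_j)\le2C_1e^{\chi k}d(y,x_j)\qquad\text{whenever }d(y,x_j)\le\rho .
\]
Put $L=3C_1e^{\chi k}$. For large $k$ we have $L^m<1/\rho$.

Let $y\in B(x_0,\rho^2)$ and $d_j=d(T^{jk}y,x_j)$. As long as $d_j\le\rho$ we have $d_{j+1}\le2C_1e^{\chi k}d_j+\rho^2$. By induction, $d_j\le L^j\rho^2<\rho$ for all $j\le m$. Thus
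\[
T^{mk}B(x_0,\rho^2)\subset B(x_m,\rho).
\]
For large $k$ the ball on the right has measure at most $1/2$, by (B). Lemma~\ref{lem:balls} and \eqref{eq:lower} now give
\[
ce^{-DK_0k}\le\mu(B(x_0,\rho^2))\le Ce^{-\eta mk}.
\]
By the choice of $m$, this is false for large $k$.
\end{proof}

\begin{lemma}\label{lem:overlap}
If $k\ge1$, $r\le e^{-K_0k}$ and $p,q\in X$, then
\[
\mu\big(B(p,r)\cap T^{-k}B(q,r)\big)\le C\|DT^k(p)\|^{-\beta}\mu(B(p,r)).
\]
\end{lemma}

\begin{proof}
Let $\sigma=\|DT^k(p)\|$, which we may assume is positive. Choose unit vectors $e,e'$ with $\langle DT^k(p)v,e'\rangle=\sigma\langle v,e\rangle$ for all $v\in T_pM$. If $|v|<r$ and $\exp_pv\in T^{-k}B(q,r)$, then \eqref{eq:taylor} gives $|DT^k(p)v-(q-T^kp)|\le2r$. Hence $|\langle v,e\rangle-t|\le2r/\sigma$, where $t=\langle q-T^kp,e'\rangle/\sigma$. Now apply (R).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
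Take $K=K_0+\Lambda+2$. Let $i<j$ be $K$-close and put $k=j-i$. Let $p$ and $r$ be the centre and radius of whichever of $B_i,B_j$ has the larger radius. Since the two balls intersect, both lie in $B=B(p,3r)$. By doubling, $\mu(B)\le C(\mu_i+\mu_j)$.

If $B\cap T^{-k}B$ is not empty, then
\[
d(T^kp,p)\le3r(1+e^{\Lambda k})\le e^{-K_0k}.
\]
Lemma~\ref{lem:expansion} with $x_0=\dots=x_m=p$ then shows that $\|DT^k(p)\|\ge e^{\chi k}$, provided $k\ge k_0$. By Lemma~\ref{lem:overlap}, or trivially if $k<k_0$,
\[
\mu(\hat B_i\cap\hat B_j)\le\mu(B\cap T^{-k}B)\le Ce^{-\beta\chi k}(\mu_i+\mu_j).
\]
Proposition~\ref{prop:reduction} gives $\sum_{i,j\in I}c_{ij}\le C\sum_{i\in I}\mu_i$ for every finite $I$. Apply Proposition~\ref{prop:spr} with $f_i=1_{\hat B_i}$ and $g_i=h_i=\mu_i$.
\end{proof}

\subsection{Applications of Theorem~\ref{thm:fixed}}\

\noindent{\it Closest approach.} Let $\mu$ be a volume satisfying (A), let $p\in M$ be any point and let $r_n\in(0,1)$. Then $d(T^nx,p)<r_n$ infinitely often for almost every $x$ if $\sum r_n^d=\infty$, and for almost no $x$ otherwise. Taking $r_n^d=n^{-1}(\log n)^{-\gamma}$ we obtain, for every $p$ and $\mu$ a.e.\ $x$,
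\[
\limsup_{n\to\infty}\frac{-\log d(T^nx,p)-\frac1d\log n}{\log\log n}=\frac1d .
\]

\noindent{\it Systems without uniform hyperbolicity.} The theorem applies to the time one map of the exponentially mixing flow with equilibria on $\T^3$ constructed by Jiang and Zhang~\cite{JZ}. It also applies to the surface diffeomorphism of Section~\ref{sec:example}.

\section{Sequences $(B_i)$ with moving centres}

\begin{thm}\label{thm:moving}
Suppose that $\mu$ is a volume and that (A) holds. Let $(B_i)$ be any sequence of balls with $E_n\to\infty$.
\begin{itemize}
\item[(i)] If there are $c,\chi'>0$ such that $\|DT^k(x)\|\ge ce^{\chi'k}$ for all $x$ and $k\ge1$, then \eqref{eq:main} holds for $\mu$ a.e.\ $x$. This condition is satisfied if $T$ is not invertible or has a dominated splitting.
\item[(ii)] In all cases there is $\kappa\in(0,1)$, depending only on the system, such that for each $\epsilon>0$ and $\mu$ a.e.\ $x$,
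\[
S_n(x)=E_n+O\big(\Theta_n^{1/2}\log^{3/2+\epsilon}\Theta_n\big),\qquad\Theta_n=E_n(\log n)^{1-\kappa}.
\]
Hence $(B_i)$ is SBC if $E_n\ge c(\log n)^\gamma$ for some $\gamma>1-\kappa$, and in particular if $\mu(B_i)\ge c/i$.
\end{itemize}
\end{thm}

Since $\mu(U)\le\mu(T^kU)$ for open sets $U$, we have $|\det DT^k|\ge c$ uniformly in $k$. So $T$ is a covering map, and
\begin{equation}\label{eq:inverse}
\|DT^k(x)\|\ge c,\qquad\|DT^k(x)^{-1}\|\le C\|DT^k(x)\|^{d-1}.
\end{equation}

\begin{lemma}\label{lem:porous}
There is $\kappa\in(0,1)$ such that $\sum_{k=1}^n\|DT^k(x)\|^{-1}\le Cn^{1-\kappa}$ for all $x$ and $n$.
\end{lemma}

\begin{proof}
Put $D_k=\|DT^k(x)\|$. By \eqref{eq:inverse}, $\|DT^k(T^bx)\|\le CD_{b+k}D_b^{d-1}$. Apply Lemma~\ref{lem:expansion} to $x_j=T^{b+jk}x$. It shows that for $k\ge k_0$ one of $D_b,D_{b+k},\dots,D_{b+mk}$ is at least $ce^{\chi k/d}$.

The increments of $\log D_k$ are bounded. Hence there are $c_1\in(0,1)$ and $n_1$, independent of $x$, such that every interval of $n\ge n_1$ positive integers contains an interval of at least $c_1n$ integers on which $\log D_k\ge c_1n$.

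Fix an integer $N>2/c_1$ and define $\kappa$ by $N^{-\kappa}=1-1/N$. For $t\ge1$ let $Z_t=\{k:\log D_k<t\}$, and let $l_0$ be least with $N^{l_0}\ge\max(n_1,t/c_1)$. If an interval of $N^l$ integers, $l>l_0$, is cut into $N$ equal parts, then one of the parts misses $Z_t$. By induction the interval contains at most $(N-1)^{l-l_0}N^{l_0}$ points of $Z_t$. It follows that $\#(Z_t\cap[1,n])\le Ct^\kappa n^{1-\kappa}$ for all $n$. Since $D_k\ge c$,
\[
\sum_{k=1}^nD_k^{-1}\le C\sum_{t=1}^\infty e^{-t}\,\#(Z_t\cap[1,n])\le Cn^{1-\kappa}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moving}]
Here $\beta=1$, and small balls of radius $r$ have measure comparable to $r^d$.

(i) Let $i<j$ be $K_0$-close. Lemma~\ref{lem:overlap} with $r=\max(r_i,r_j)$ gives
\[
\mu(\hat B_i\cap\hat B_j)\le Ce^{-\chi'(j-i)}(\mu_i+\mu_j),
\]
and we conclude as in Theorem~\ref{thm:fixed}.

If $T$ is not invertible, then every point has at least two preimages. The Jacobian $J$ of $T$ with respect to $\mu$ is continuous and satisfies $\sum_{Ty=x}1/J(y)=1$. So $\min J>1$, and $\|DT^k\|$ grows exponentially. If $T$ has a dominated splitting, then $\|DT^k\|\,\|(DT^k)^{-1}\|$ grows exponentially, and so does $\|DT^k\|$ by \eqref{eq:inverse}.

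(ii) By (i) we may assume that $T$ is a diffeomorphism. Then $T^{-1}$ satisfies the same hypotheses, and we choose $K_0$ and $\kappa$ to serve for both maps. Let $i,j$ be $K_0$-close with $r_j\le r_i$, and put $k=j-i$, which may have either sign. Then $|k|\le C\ell_i$, and Lemma~\ref{lem:overlap} gives
\[
\mu(\hat B_i\cap\hat B_j)\le C\mu_i\|DT^k(p_i)\|^{-1}.
\]
Sum over $j$ using Lemma~\ref{lem:porous}. Proposition~\ref{prop:reduction} yields
\[
\sum_{i,j\in I}c_{ij}\le C\sum_{i\in I}h_i,\qquad h_i=\mu_i\ell_i^{1-\kappa}\in[\mu_i,1].
\]
The terms $h_i$ with $\mu_i<i^{-2}$ have a finite sum, and the others satisfy $\ell_i\le1+2\log i$. Hence $\sum_{i\le n}h_i\le C\Theta_n$ for large $n$, and Proposition~\ref{prop:spr} applies. Finally, if $E_n\ge c(\log n)^\gamma$ with $\gamma>1-\kappa$, then $\Theta_n\le CE_n^{2-\epsilon'}$ for some $\epsilon'>0$.
\end{proof}

\section{A sequence of balls which is not Borel--Cantelli}\label{sec:example}

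\begin{thm}\label{thm:example}
Let $\alpha=1/1500$. There are a closed surface $M$, a $C^{1+\alpha}$ diffeomorphism $T$ of $M$ which preserves a smooth area $\mu$ and satisfies (A), and a sequence of balls $(B_i)$ with $\sum_i\mu(B_i)=\infty$, such that for $\mu$ a.e.\ $x$ we have $T^ix\in B_i$ for only finitely many $i$.
\end{thm}

We construct the map and the balls here, and verify (A) in the Appendix. In this section and the Appendix, $K=1500$ and $n_0$ is a sufficiently large integer. The constants do not depend on $n_0$ or on the index $j$. We write $R_\omega$ for the rotation by $\omega$.

\subsection{The surface}
Let $A$ be the automorphism of $\T^2$ given by $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Choose linear coordinates $(u,s)$ in which $A=\mathrm{diag}(\lambda,\lambda^{-1})$ with $\lambda>1$, scaled so that $(1,1)$ is a lattice vector. We use the Euclidean metric of these coordinates, with basis $e_u,e_s$.

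Blow up the origin as in~\cite{KL}. That is, near $0$ write
\[
(u,s)=\mathrm{sgn}(\varrho)\sqrt{2|\varrho|}\,e_\vartheta,\qquad e_\vartheta=(\cos\vartheta,\sin\vartheta),
\]
and use $(\varrho,\vartheta)$, modulo $(\varrho,\vartheta)\sim(-\varrho,\vartheta+\pi)$, as smooth coordinates. This gives a closed surface $M$ in which the origin is replaced by the circle $\varrho=0$. We identify the complement of the circle with $\T^2\setminus\{0\}$.

Since $|du\,ds|=|d\varrho\,d\vartheta|$, normalized Lebesgue measure is a smooth area $\mu$ on $M$. The map $A$ lifts to a smooth diffeomorphism of $M$, given near the circle by $(\varrho,\vartheta)\mapsto(\varrho|Ae_\vartheta|^2,\arg Ae_\vartheta)$. We give $M$ a metric which is the flat one outside a small neighbourhood of the circle. The chart $\Psi\colon(u,s)\mapsto(\varrho,\vartheta)$, with $\varrho>0$, satisfies
\[
D\Psi(re_\vartheta)=\mathrm{diag}(r,r^{-1})R_{-\vartheta},\qquad\|D^2\Psi(re_\vartheta)\|\le Cr^{-2}.
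\]

\subsection{A distinguished orbit}
The point $w=(1,0)\equiv(0,-1)$ is homoclinic to $0$, since $A^kw\equiv(\lambda^k,0)\equiv(0,-\lambda^{-k})$. For $j\ge0$ put
\[
n_j=10^jn_0,\quad\Xi_j=\lambda^{n_j},\quad t_0=0,\quad t_{j+1}=t_j+2n_j,\quad k_j=t_j+n_j .
\]
Note that $t_j<\frac29n_j$. Define points of $\T^2$ by
\[
z=-w+\sum_{j\ge1}A^{-t_j}w,\qquad z_k=A^kz .
\]
If $t_j$ is a time nearest to $k$, then $z_k$ lies within $C\lambda^{-n_0}$ of $A^{k-t_j}w$ when $j\ge1$, and of $-A^kw$ when $j=0$. No non-zero lattice vector lies on an axis, so the points $\pm A^lw$ are all distinct. They accumulate only at $0$. Hence there is $\epsilon_0>0$ such that
\begin{equation}\label{eq:isolated}
|z_k-z|\ge\epsilon_0\qquad(k\ne0).
\end{equation}

For $j\ge1$ put $\epsilon_j=\Xi_{j-1}^{-2}$ and $y_j=z_{k_j}$. Then $y_j=\Xi_j^{-1}\big((1,-1)+O(\epsilon_j)\big)$. The matrix $Y_j=D\Psi(y_j)$ has determinant one and $\|Y_j^{\pm1}\|\le\Xi_j$. If $\omega$ is small and $\sin\omega=2b|y_j|^2$ with $0\le b\le2$, then the formula for $D\Psi$ gives
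\[
Y_j^{-1}R_\omega Y_j=\begin{pmatrix}1-b&-b\\b&1+b\end{pmatrix}+O(\epsilon_j).
\]
Choose $b=1+O(\epsilon_j)$ so that the upper left entry is exactly $2\Xi_j^{-2}$. Call the resulting angle $\omega_j$ and the resulting matrix $P_j$. Then $0<\omega_j\le C\Xi_j^{-2}$ and
\[
Q_j:=A^{n_j}P_jA^{n_j}=Q+O(\epsilon_j),\qquad Q=\begin{pmatrix}2&-1\\1&0\end{pmatrix},\qquad Q^j=\begin{pmatrix}j+1&-j\\j&1-j\end{pmatrix}.
\]

Put $N_0=I$ and $N_j=Q_j\cdots Q_1=Q^jZ_j$. Then $Z_j=(I+O(j^2\epsilon_j))Z_{j-1}$. So $\|Z_j-I\|\le1/10$, and $Z_j$ converges to a matrix $Z$ with $\|Z_j-Z\|=O(j^{-2})$. Consequently
\begin{equation}\label{eq:N}
\|N_j\|\le C(j+1),\qquad(N_j)_{uu}\ge\tfrac12,\qquad\|Q^jZN_j^{-1}\|\le C .
\end{equation}

\subsection{The map}
Fix a smooth non-increasing function $\zeta$ with $\zeta=1$ on $[0,1/2]$ and $\zeta=0$ on $[1,\infty)$. For $j\ge1$ define
\[
\tau_j(y)=R_{\omega_j\zeta(\Xi_j^K|y|)}\,y,\qquad f_j(y_j+v)=y_j+Y_j^{-1}\tau_j(Y_jv).
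\]
Extended by the identity, $f_j$ is a smooth area preserving diffeomorphism. It fixes $y_j$, has derivative $P_j$ there, and is supported within distance $\Xi_j^{1-K}$ of $y_j$. These supports are disjoint. Put
\[
T_J=A\circ f_1\circ\dots\circ f_J,\qquad T=\lim_{J\to\infty}T_J .
\]

\begin{lemma}
The map $T$ is an area preserving $C^{1+\alpha}$ diffeomorphism of $M$.
\end{lemma}

\begin{proof}
In the chart $\Psi$ the map $f_j$ equals $\Phi\circ\tau_j\circ\Phi^{-1}$, where $\Phi(y)=\Psi(y_j+Y_j^{-1}y)$. We have $D\Phi(0)=I$ and $\|D^2\Phi\|\le C\Xi_j^4$, so $\|D\Phi-I\|\le C\Xi_j^{4-K}$ on the support of $\tau_j$. Also $\|D\tau_j-I\|\le C\Xi_j^{-2}$ and $\|D^2\tau_j\|\le C\Xi_j^{K-2}$. Thus, in the chart,
\[
\|Df_j-I\|\le C\Xi_j^{-2},\qquad\|D^2f_j\|\le C\Xi_j^{K-2},
\]
and hence $\|f_j-\mathrm{id}\|_{C^{1+\alpha}}\le C\Xi_j^{\alpha K-2}=C\Xi_j^{-1}$. The same bounds hold for $f_j^{-1}$. Since the supports are disjoint, the compositions and their inverses converge in $C^{1+\alpha}$.
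\end{proof}

If $z_k$ lies in the support of $f_j$, then $|z_{k-k_j}-z|\le\lambda^{k_j}\Xi_j^{1-K}<\epsilon_0$, so $k=k_j$ by \eqref{eq:isolated}. Therefore $(z_k)$ is also an orbit of $T$. With $x_*=z_{t_1}$ and $l_j=t_{j+1}-t_1$, in the coordinates $(u,s)$,
\begin{equation}\label{eq:derivative}
DT^{l_j}(x_*)=N_j .
\end{equation}
The points $x_*$ and $T^{l_j}x_*$ are close to $w$, where the metric is flat.

\subsection{The balls}
The matrix $Q$ is conjugate to $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$. By \eqref{eq:N}, there is one invertible linear map which, for every $j$, sends the ellipse $N_j^{-1}B(0,2)$ into the parallelogram
\[
\Pi_j=\{(a,b):|a|\le1,\ |b+ja|\le1\}.
\]
By Besicovitch's theorem~\cite{Bes}, there is a compact set $\mathcal K\subset\R^2$ of measure zero which contains a translate of the segment $\{(a,-ta):|a|\le1\}$ for every $t\in[0,1]$. For $j\le m$, the map $(a,b)\mapsto(a,b/m)$ sends $\Pi_j$ to within $1/m$ of the segment with $t=j/m$. The area of the closed $1/m$-neighbourhood of $\mathcal K$ tends to zero. So for each $q\ge1$ we can find $m$ and vectors $v_1,\dots,v_m$ with
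\[
\mathrm{area}\bigcup_{j=1}^m\big(v_j+N_j^{-1}B(0,2)\big)\le2^{-q}m .
\]

Consider the balls $B^j=B(T^{l_j}x_*+rN_jv_j,\,r)$ for $1\le j\le m$. By \eqref{eq:derivative} we can choose $r\le m^{-1/2}$ so small that
\[
T^{-l_j}B^j\subset x_*+r\big(v_j+N_j^{-1}B(0,2)\big)\qquad(1\le j\le m).
\]
Then
\[
\sum_{j}\mu(B^j)\ge cmr^2,\qquad\mu\Big(\bigcup_jT^{-l_j}B^j\Big)\le C2^{-q}mr^2 .
\]

We build $(B_i)$ in successive stages $q=1,2,\dots$. Stage $q$ consists of $\lceil1/(mr^2)\rceil$ consecutive time blocks of length $l_m$. In a block which starts just after time $t$ we put $B_{t+l_j}=B^j$. At the unused times $i$ we put any ball of radius $2^{-i}$. Almost every orbit enters only finitely many of these last balls.

Each stage contributes at least $c$ to $\sum_i\mu(B_i)$, so the sum diverges. By invariance of $\mu$, the set of points which enter one of the balls $B^j$ of stage $q$ at the prescribed time has measure at most $C2^{-q}$. This is summable in $q$. Together with Proposition~\ref{prop:mixing} below, this proves Theorem~\ref{thm:example}.\qed

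\section{Discussion}

We have not been able to settle the following questions.

\noindent(1) The map in Theorem~\ref{thm:example} is only $C^{1+\alpha}$ with $\alpha$ small. Is there a $C^2$ or $C^\infty$ example? By Theorem~\ref{thm:moving}, it would have to be invertible and have no dominated splitting.

\noindent(2) What is the weakest growth condition on $E_n$ which makes all sequences of balls SBC? Theorem~\ref{thm:moving} shows that a power of $\log n$ less than one suffices, and Theorem~\ref{thm:example} shows that divergence does not.

\noindent(3) Does Theorem~\ref{thm:fixed} hold for $C^1$ maps? The H\"older continuity of $DT$ enters through \eqref{eq:taylor}.

\appendix
\section{Exponential mixing of the example}

\begin{prop}\label{prop:mixing}
The map $T$ of Section~\ref{sec:example} satisfies (A).
\end{prop}

We move all the perturbations to the single point $z$ by a conjugacy. We then treat them as small errors in an anisotropic Sobolev norm of the type introduced in~\cite{BKL,BT}. Until the last step we work on $\T^2$.

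\subsection{Moving the perturbations to one point}
Put $g_j=A^{-k_j}f_jA^{k_j}$, $G_0=\mathrm{id}$ and $G_j=g_j\circ\dots\circ g_1$. With $F_j=Y_jA^{k_j}$ we have
\[
g_j(z+v)=z+F_j^{-1}\tau_j(F_jv),\qquad\|F_j^{\pm1}\|\le\Xi_j^3 .
\]
So $g_j$ is supported within $\Xi_j^{3-K}$ of $z$ and is affine on $B(z,\Xi_j^{-K-4})$. The matrix $\Gamma_j=DG_j(z)$ equals $A^{-t_{j+1}}N_jA^{t_1}$. By \eqref{eq:N},
\begin{equation}\label{eq:Gamma}
\|\Gamma_j^{\pm1}\|\le\Xi_j^3=\Xi_{j+1}^{3/10},\qquad(\Gamma_j)_{uu}\ge2\Xi_j^{-3}.
\end{equation}
Put $\delta_j=\Xi_j^{4-K}$, $W_j=B(z,\delta_j)$ and $2W_j=B(z,2\delta_j)$.

\begin{lemma}\label{lem:geometry}
For $j\ge1$, the map $G_{j-1}$ is affine on $2W_j$, and $G_j=G_{j-1}$ outside $W_j$. Let $G=(G^u,G^s)$ be either $G_{j-1}$ or $G_j$. Then $\|DG^{\pm1}\|\le\Xi_j^7$ everywhere, and on $2W_j$
\[
\|D^lG\|\le\Xi_j^{40}\delta_j^{1-l}\quad(2\le l\le5),\qquad\partial_uG^u\ge\Xi_j^{-3}.
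\]
\end{lemma}

\begin{proof}
Suppose that $G_{j-1}$ is affine on $2W_j$. By \eqref{eq:Gamma}, $G_{j-1}(W_j)$ contains the support of $g_j$, so $G_j=G_{j-1}$ outside $W_j$. Moreover $G_j$ is affine on $B(z,\Xi_j^{-K-5})$, which contains $2W_{j+1}$. This proves the first two claims by induction.

On $2W_j$ we have $G_j(z+v)=z+F_j^{-1}\tau_j(F_j\Gamma_{j-1}v)$. The upper bounds follow from this formula and $\|D^l\tau_j\|\le C\Xi_j^{K(l-1)}$, using induction outside $W_j$. The lower bound for $G_{j-1}$ follows from \eqref{eq:Gamma}.

For $G_j$, put $v=F_j\Gamma_{j-1}e_u$ and $e=F_je_s$. Since $\det F_j=1$, we have $\partial_uG_j^u=\det(D\tau_j(y)v,e)$ for a suitable $y$. The vector $v$ is a positive multiple of
\[
Y_jA^{n_j}N_{j-1}e_u,
\]
and hence, by \eqref{eq:N}, of $Y_j(e_u+O(j\Xi_j^{-2})e_s)$. By the formula for $D\Psi$, both $v$ and $e$ point almost along the positive second axis. So the oriented angle $\gamma$ from $v$ to $e$ is small. Since $\det(R_{\omega_j}v,e)=(\Gamma_j)_{uu}>0$, we have $\gamma>\omega_j$.

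Write $\omega(t)=\omega_j\zeta(\Xi_j^Kt)$ and $\hat y=y/|y|$. Then
\[
D\tau_j(y)v=R_{\omega(|y|)}\big(v+|y|\omega'(|y|)\langle\hat y,v\rangle R_{\pi/2}\hat y\big),
\]
where $-C\omega_j\le|y|\omega'(|y|)\le0$. Thus $D\tau_j(y)$ turns $v$ by an angle in $[-C\omega_j,\omega_j]$, and changes its length by a factor $1+O(\omega_j)$. Therefore
\[
\partial_uG_j^u\ge\tfrac12|v||e|\sin(\gamma-\omega_j)=\tfrac12(\Gamma_j)_{uu}\ge\Xi_j^{-3}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:conjugacy}
For each $J\ge1$ there is a smooth area preserving diffeomorphism $H$ with $H\circ T_J=A\circ G_J\circ H$ and $\|DH^{\pm1}\|\le\Xi_J^{10}$.
\end{lemma}

\begin{proof}
For $0\le k\le k_J$, let $j(k)$ be the least $j\ge1$ with $k_j\ge k$, and put
\[
H_k=A^k(g_J\circ\dots\circ g_{j(k)})A^{-k}.
\]
Put $H_k=\mathrm{id}$ for $k>k_J$. The map $H_k$ is supported in $V_k=A^kW_{j(k)}$, which lies within $\epsilon_0/3$ of $z_k$. By \eqref{eq:isolated}, $V_0\cap V_l=\emptyset$ for $l\ge1$. Since $V_k\subset A^kV_0$ and $V_{k+l}\subset A^kV_l$, the sets $V_k$ are pairwise disjoint.

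Let $H=\prod_{k\ge1}H_k$. The map $A^{-1}H_{k+1}A$ equals $H_kf_j^{-1}$ if $k=k_j$ with $1\le j\le J$, and equals $H_k$ otherwise. Also $f_j$ is supported in $V_{k_j}$, and $H_0=G_J$. Hence $A^{-1}HA=G_JH(f_1\cdots f_J)^{-1}$, which is the required identity. Finally, $\|DH^{\pm1}\|\le\lambda^{2k_J}\prod_{j\le J}C\Xi_j^6\le\Xi_J^{10}$.
\end{proof}

\subsection{An anisotropic norm}
The frequencies $\xi=(\xi_u,\xi_s)$ of the characters $e_\xi$ of $\T^2$ form an $A$-invariant lattice. The product $|\xi_u\xi_s|$ is bounded below for $\xi\ne0$, since otherwise powers of $A$ would produce arbitrarily short lattice vectors. We rescale the frequencies so that $|\xi_u\xi_s|\ge1$, and write $|\xi|=\max(|\xi_u|,|\xi_s|)$.

Put $\sigma=1/24$ and
\[
\nu(\xi)=\begin{cases}|\xi_s|^\sigma&\text{if }|\xi_s|\ge|\xi_u|,\\|\xi_u|^{-\sigma}&\text{otherwise.}\end{cases}
\]
Then $|\xi_u|^{-\sigma}\le\nu(\xi)\le|\xi_s|^\sigma$ and $\nu(A\xi)\le\lambda^{-\sigma}\nu(\xi)$. For smooth functions of mean zero define
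\[
\|f\|_*^2=\sum_{\xi\ne0}\nu(\xi)^2|\hat f(\xi)|^2,\qquad\|f\|_{\pm\sigma}^2=\sum_{\xi\ne0}|\xi|^{\pm2\sigma}|\hat f(\xi)|^2 .
\]
We have $\|f\|_{-\sigma}\le\|f\|_*\le\|f\|_\sigma$. Define operators by
\[
Uf=f\circ A,\qquad\mathcal D_jf=f\circ G_j-f\circ G_{j-1}.
\]
Since $Ue_\xi=e_{A\xi}$, we have $\|U\|_*\le\lambda^{-\sigma}$. Put $m_j=Kn_j/3$.

\begin{lemma}\label{lem:block}
The operator $\mathcal E_j=U^{m_j}\mathcal D_jU^{m_j}$ satisfies $\|\mathcal E_j\|_*\le\lambda^{-\sigma m_j/2}$.
\end{lemma}

\begin{proof}
We drop the index $j$ and put $b=\lambda^{-m/2}=\Xi^{-K/6}$. Let $\Pi_u$ and $\Pi_s$ be the Fourier projections onto the cones
\[
\mathcal C_u=\{|\xi_s|\le b|\xi_u|\},\qquad\mathcal C_s=\{|\xi_u|\le b|\xi_s|\}.
\]
The definition of $\nu$ gives, for all $\xi\ne0$,
\[
\nu(A^{-m}\xi)\ge\lambda^{\sigma m}|\xi|^{-\sigma},\qquad\nu(A^m\xi)\le\lambda^{-\sigma m}|\xi|^\sigma .
\]
It also gives $\nu(A^{-m}\xi)\ge\lambda^{\sigma m/2}|\xi|^\sigma$ for $\xi\notin\mathcal C_u$, and $\nu(A^m\xi)\le\lambda^{-\sigma m/2}|\xi|^{-\sigma}$ for $\xi\notin\mathcal C_s$. Hence, for $h=U^mf$ and any $F$,
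\begin{gather*}
\|\Pi_uh\|_{-\sigma}\le\lambda^{-\sigma m}\|f\|_*,\qquad\|h-\Pi_uh\|_\sigma\le\lambda^{-\sigma m/2}\|f\|_*,\\
\|U^mF\|_*\le\lambda^{-\sigma m}\|\Pi_sF\|_\sigma+\lambda^{-\sigma m/2}\|F\|_{-\sigma}.
\end{gather*}
Composition with an area preserving diffeomorphism $G$ is an isometry of $L^2$ and has norm at most $C\|DG\|$ on $H^1$. By interpolation and duality, $\mathcal D$ has norm at most $C\Xi^{7\sigma}\le C\lambda^{\sigma m/4}$ for both norms $\|\cdot\|_{\pm\sigma}$. Taking $F=\mathcal Dh$ we obtain
\begin{equation}\label{eq:block}
\|\mathcal E\|_*\le C\lambda^{-3\sigma m/4}+\lambda^{-2\sigma m}\|\Pi_s\mathcal D\Pi_u\|_{-\sigma\to\sigma}.
\end{equation}

Let $\xi'\in\mathcal C_u$ and $\xi\in\mathcal C_s$ be non-zero, and put $t=\max(|\xi|,|\xi'|)$. Insert a cutoff at scale $\delta$ which equals $1$ on $W$ and is supported in $2W$. The coefficient $\langle\mathcal De_{\xi'},e_\xi\rangle$ becomes the difference of two oscillatory integrals over $2W$. Up to a constant factor their phases are $\langle\xi',G(y)\rangle-\langle\xi,y\rangle$, with $G$ as in Lemma~\ref{lem:geometry}.

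If $|\xi|\ge4\Xi^7|\xi'|$, the gradient of the phase has length at least $t/2$. Otherwise its $u$-derivative has absolute value at least
\[
(\Xi^{-3}-5b\Xi^7)|\xi'|\ge c\Xi^{-10}t .
\]
After rescaling $2W$ to unit size, the gradient is at least $c\delta t\Xi^{-10}$, and the derivatives of orders $2$ to $5$ are at most $C\delta t\Xi^{40}$. So each integration by parts gains a factor $C\Xi^{60}/(\delta t)$. Four of them, combined with the trivial bound, give
\[
|\langle\mathcal De_{\xi'},e_\xi\rangle|\le C\delta^2(1+|\xi|/R)^{-2}(1+|\xi'|/R)^{-2},\qquad R=\Xi^{60}/\delta=\Xi^{56+K}.
\]

For $t\ge R\ge1/b$, each cone contains at most $Cbt^2$ frequencies of size at most $t$. Hence the sum of $|\xi|^{2\sigma}(1+|\xi|/R)^{-4}$ over either cone is at most $CbR^{2+2\sigma}$. The Hilbert--Schmidt norm of the last operator in \eqref{eq:block} is therefore at most
\[
C\delta^2bR^{2+2\sigma}=C\,\Xi^{120-K/6+(56+K)/12}\le C,
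\]
because $K=1500$. The lemma follows from \eqref{eq:block} since $n_0$ is large.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:mixing}}
Fix $J\ge1$. Composition with $A\circ G_J$ is the operator $\mathcal U=(I+\sum_{j\le J}\mathcal D_j)U$. Expand $\mathcal U^n$ as a sum of words
\[
U^{a_0}\mathcal D_{j_1}U^{a_1}\cdots\mathcal D_{j_q}U^{a_q},\qquad a_0\ge0,\quad a_1,\dots,a_q\ge1,\quad\textstyle\sum a_i=n .
\]
The function $\mathcal D_jf$ is supported in $W_j$, and depends only on the values of $f$ in $G_{j-1}(W_j)\subset B(z,\Xi_j\delta_j)$. For $|a|\le2m_j$, the map $A^a$ sends this last ball to within $\Xi_j^{5-K/3}<\epsilon_0/2$ of $z_a$. By \eqref{eq:isolated},
\[
\mathcal D_iU^a\mathcal D_j=0\qquad\text{for }1\le a\le2\max(m_i,m_j).
\]
So every non-zero word, multiplied on both sides by $U^{m_J}$, is a product of letters $U$ and $\mathcal E_j$. If we give $U$ length $1$ and $\mathcal E_j$ length $2m_j$, the total length is $n+2m_J$. Different words give different sequences of letters.

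Put $\theta=\lambda^{-\sigma/8}$. Then $\|U\|_*\le\theta^8$ and, by Lemma~\ref{lem:block}, $\|\mathcal E_j\|_*\le\theta^{4m_j}$. For large $n_0$ it follows that
\[
\|U^{m_J}\mathcal U^nU^{m_J}\|_*\le\theta^n\sum_{l\ge0}\Big(\theta^7+\sum_{j\ge1}\theta^{2m_j}\Big)^l\le C\theta^n .
\]
For smooth $\phi,\psi$ of mean zero this gives
\[
\Big|\int\phi\cdot\mathcal U^n\psi\,d\mu\Big|\le C\theta^n\|U^{m_J}\phi\|_\sigma\|U^{-m_J}\psi\|_\sigma\le C\lambda^{2\sigma m_J}\theta^n\|\phi\|_\sigma\|\psi\|_\sigma .
\]
By Lemma~\ref{lem:conjugacy} and approximation, the correlation at time $n$ under $T_J$ of two Lipschitz functions on $\T^2$ is at most $C\Xi_J^{43}\theta^n\|\phi\|_{\Lip}\|\psi\|_{\Lip}$. Here $C$ does not depend on $J$.

Given a large $n$, let $J$ be maximal with $\Xi_J\le\theta^{-n/100}$. The supports of the maps $f_j$ with $j>J$ have total measure at most $C\Xi_{J+1}^{-2K}\le C\theta^n$. So $T^n=T_J^n$ outside a set of measure $Cn\theta^n$.

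Finally, let $\phi,\psi$ be Lipschitz on $M$ with norm at most one. As in the transfer argument of~\cite{JZ}, we cut them off near the singular set. Multiply each by a function which vanishes within flat distance $\epsilon=\theta^{n/10}$ of $0$ and equals $1$ beyond distance $2\epsilon$. This changes them by at most $C\epsilon^2$ in $L^1$. Since $\|D\Psi(y)\|\le C/|y|$, the products have Lipschitz norm at most $C/\epsilon$ on $\T^2$. The correlation of $\phi$ and $\psi$ under $T^n$ is therefore at most
\[
C\big(\epsilon^2+n\theta^n+\epsilon^{-2}\Xi_J^{43}\theta^n\big)\le C\theta^{n/5}.
\]
This proves (A).\qed

\end{document}
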